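\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\oU}{\mathrm{U}}
\newcommand{\oO}{\mathrm{O}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oB}{\mathrm{B}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cas}{\mathrm{Cas}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bs}{\backslash}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
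\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Nonvanishing beyond generic representations]{The nonvanishing hypothesis at infinity beyond generic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the nonvanishing hypothesis at infinity for $\GL(n)\times\GL(n-1)$ for unitary cohomological representations which need not be tempered or generic, and also for the corresponding pairs of unitary and orthogonal groups. We determine the rank of the archimedean modular symbol in every degree.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Sun \cite{Sun1} proved the nonvanishing hypothesis at infinity for essentially tempered representations of $\GL(n)\times\GL(n-1)$. Our purpose is to remove temperedness from his theorem, and to extend it to unitary and orthogonal groups.

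We begin with general linear groups. Let $\Bbbk$ be $\R$ or $\C$, let $n\geq2$, and consider the real Lie groups
\[
 G_\R:=\GL_n(\Bbbk)\times\GL_{n-1}(\Bbbk)\supset H_\R:=\GL_{n-1}(\Bbbk),
\]
the embedding being $h\mapsto(\operatorname{diag}(h,1),h)$. Write $G\supset H$ for their complexifications, $\theta$ for the standard Cartan involution, and $Z_G$ for the center of $G$. Put
\[
 K:=(G^\theta)^\circ,\qquad C:=K\cap H,\qquad \tilde K:=KZ_G^\circ,\qquad d:=\dim\h/\fc .
\]
Gothic letters denote Lie algebras, $^\circ$ the identity component, and $^\vee$ the dual. Thus $d=n(n-1)/2$ if $\Bbbk=\R$, and $d=(n-1)^2$ if $\Bbbk=\C$.

Fix an irreducible algebraic representation $F$ of $G$ and an algebraic character $\chi$ of $H$. As in \cite{Sun1}, we assume throughout that they are compatible, that is, that there is a nonzero element
\begin{equation}\label{compat}
 \phi_F\in\Hom_H(F^\vee,\chi^{-1}).
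\end{equation}
Let $\Omega(F)$ be the set of irreducible Casselman--Wallach representations $\pi=\pi_n\widehat\otimes\pi_{n-1}$ of $G_\R$ with the following properties:
\begin{itemize}
\item $\oH^*(\g,K;F^\vee\otimes\pi)\neq0$;
\item each of $\pi_n$ and $\pi_{n-1}$ is either generic or essentially unitarizable (unitarizable on the derived group).
\end{itemize}
By a \emph{period} of $\pi$ we mean a continuous linear functional $\phi_\pi$ on $\pi$ such that $\phi_\pi(h.v)=\chi(h)\phi_\pi(v)$ for all $h\in H_\R^\circ$ and $v\in\pi$.

\begin{introtheorem}\label{A}
Let $\pi\in\Omega(F)$ be infinite dimensional, and let $\phi_\pi$ be a nonzero period of $\pi$. Then the archimedean modular symbol
\begin{equation}\label{symbol}
 \oH^d(\g,\tilde K;F^\vee\otimes\pi)\longrightarrow\oH^d(\h,C;\C)\cong\C,
\end{equation}
defined by restriction and by $\phi_F\otimes\phi_\pi$, is nonzero.
\end{introtheorem}

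The two main theorems of \cite{Sun1} are the cases $\Bbbk=\R$ and $\Bbbk=\C$ with $\pi$ essentially tempered and $\phi_\pi$ given by the Rankin--Selberg integral. In those cases $d$ is the lowest degree in which $\pi$ has cohomology. No such coincidence is assumed here. Finite dimensional representations have to be excluded: for $\Bbbk=\R$, $n=2$ and $\pi=F=\C$, the source of \eqref{symbol} is zero.

\begin{example}
Let $\Bbbk=\C$, and let $F$ and $\chi$ be trivial. A unitary cohomological representation of $\GL_n(\C)$ is given by a partition of the list $\frac{n-1}2,\frac{n-3}2,\dots,\frac{1-n}2$ into intervals. An interval with $m$ elements and midpoint $a$ contributes $(z/\bar z)^a\boxtimes S_m$ to the Arthur parameter, where $S_m$ is the irreducible representation of $\mathrm{SL}_2(\C)$ of dimension $m$. Merge the lists for $n$ and $n-1$ into one list of $2n-1$ numbers. By the nontempered Gan--Gross--Prasad conjecture \cite{GGP}, proved here by Chen--Chen and Boisseau (see \cite{CC}), $\pi_n\widehat\otimes\pi_{n-1}^\vee$ has a nonzero period exactly when both partitions come from one partition of the merged list into intervals of odd size. The number of such pairs is the $(2n-1)$-st Fibonacci number: $2,5,13,34,\dots$. Only one of them is generic. Theorem \ref{A} applies to all of them except the trivial representation.
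\end{example}

Now let $(G_\R,H_\R)$ be either the pair above or one of the pairs
\begin{equation}\label{pairs}
\begin{gathered}
 (\oU(p,q)\times\oU(p-1,q),\ \oU(p-1,q)),\\
 (\SO(p,q)\times\SO(p-1,q),\ \SO(p-1,q)),\\
 (\SO_n(\C)\times\SO_{n-1}(\C),\ \SO_{n-1}(\C)),
\end{gathered}
\end{equation}
where $p\geq1$ and $p+q\geq2$. We keep all the notation, taking for $\theta$ a Cartan involution which preserves $H$. For the pairs \eqref{pairs}, $\Omega(F)$ consists of the essentially unitarizable irreducible representations with $\oH^*(\g,K;F^\vee\otimes\pi)\neq0$. Write $\pi_K$ for the space of $K$-finite vectors.

\begin{introtheorem}\label{B}
For every $\pi\in\Omega(F)$ and every $i$, the map
\[
 \oH^i(\g,K;F^\vee\otimes\pi)\longrightarrow\oH^i(\h,C;\chi^{-1}\otimes\pi_K)
\]
defined by restriction and by $\phi_F$ is surjective. Consequently, every nonzero period of $\pi$ induces a nonzero map
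\[
 \oH^d(\g,K;F^\vee\otimes\pi)\longrightarrow\oH^d(\h,C;\C).
\]
\end{introtheorem}

The theorem holds with the same proof for representations of $G_\R^\circ$, and it has the following global meaning. Take $F$ and $\chi$ trivial. Let $\Gamma\subset G_\R^\circ$ be a torsion free cocompact lattice which meets $H_\R^\circ$ in a cocompact lattice, and let $\pi\subset L^2(\Gamma\bs G_\R^\circ)$ be irreducible and cohomological. Then the period integral over $(\Gamma\cap H_\R^\circ)\bs H_\R^\circ$ is nonzero on $\pi$ if and only if the totally geodesic cycle defined by $H$ pairs nontrivially with the cohomology contributed by $\pi$.

Both theorems come from a topological description of the restriction map. A $\theta$-stable parabolic subgroup $Q\subset G$ determines a $(\g,K)$-module $V_F(Q)$, which depends only on the $K$-conjugacy class of $Q$ (Section \ref{geom}). These modules include the Vogan--Zuckerman modules $A_\fq(\lambda)$, and $\pi_K$ is a direct sum of such modules for every $\pi\in\Omega(F)$. Cohomology of spaces is taken with complex coefficients, in the classical topology.

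\begin{introtheorem}\label{C}
Let $V=V_F(Q)$ and $c=\dim\g/(\fk+\fq)$. If no $K$-conjugate of $Q$ satisfies $\h+\fq=\g$, then $\oH^*(\h,C;\chi^{-1}\otimes V)=0$ and $\Hom_{\h,C}(V,\chi)=0$. Otherwise, assume that $\h+\fq=\g$, and put
\[
 R:=Q\cap H,\qquad S:=(Q\cap K)\bs Q,\qquad Y:=(R\cap K)\bs R.
\]
\begin{enumerate}
\item[(a)] For every $i$ there is a commutative diagram
\[
\begin{CD}
 \oH^i(\g,K;F^\vee\otimes V)@>>>\oH^i(\h,C;\chi^{-1}\otimes V)\\
 @V\cong VV @VV\cong V\\
 \oH^{i-c}(S)@>\text{restriction}>>\oH^{i-c}(Y),
\end{CD}
\]
and its horizontal arrows are surjective.
\item[(b)] The space $\Hom_{\h,C}(V,\chi)$ is one dimensional if the unipotent radical of $R$ lies in $K$, and is zero otherwise.
\item[(c)] For nonzero $\phi\in\Hom_{\h,C}(V,\chi)$, the map $\oH^i(\g,K;F^\vee\otimes V)\to\oH^i(\h,C;\C)$ induced by $\phi_F\otimes\phi$ has the same rank as the restriction map $\oH^{d-i}(C\bs H)\to\oH^{d-i}(Y)$.
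\end{enumerate}
\end{introtheorem}

The work that followed \cite{Sun1} on general linear groups concerns generic representations. Li--Liu--Sun \cite{LLS} proved the archimedean period relations in the essentially tempered case. Jin--Liu--Sun \cite{JLS} extended these relations, and with them the nonvanishing, to all generic cohomological representations. At complex places the modular symbol was evaluated by Hara--Miyazaki--Namikawa \cite{HMN} and Jin--Tian \cite{JT}. For nontempered representations, the closest result known to us is the nonvanishing theorem of Kobayashi--Speh \cite[Chapter 12]{KS1} for the rank one pair $(\oO(m+1,1),\oO(m,1))$. In \cite{Sun2}, Sun used an open orbit to construct invariant functionals on cohomologically induced modules which are nonzero on the bottom layer. Our theorems apply to an arbitrary functional. They do not evaluate the modular symbol for a normalized period, and we do not assert that the functional in Theorem \ref{C}(b) is continuous.

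The idea of the proof is as follows. The group $H$ acts simply transitively on an open subset $U$ of the flag variety of $G$, and the complement of $U$ is the zero set of an $H$-invariant section $t$ of a line bundle. The module $V$ consists of the global sections of a twisted $D$-module. We show that multiplication by $t$ induces an isomorphism on $(\h,C)$-cohomology. Inverting $t$, we may replace $V$ by the sections over $U$, whose $(\h,C)$-cohomology is the de Rham cohomology of $Y$. It remains to extend cohomology classes from $Y$ to $S$, and this is done with characteristic classes. The multiplicity one theorem and the positivity of matrix coefficients, on which \cite{Sun1} rests, are not used.

Several ingredients have antecedents. The open orbit, translation functors, and the nonvanishing of invariant functionals on Cartan and PRV components all appear in \cite{Sun1}. The stability of branching multiplicities under translation is due to Harris, Kobayashi and Speh \cite{HKS,KS2,Ko}. Our Proposition \ref{trans} is a statement of this kind, for compatible weights and in all cohomological degrees. A different geometric interpretation of higher branching spaces, by localization on $H\bs G$, was given by W.-W.~Li \cite{Li}.

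Section \ref{s2} collects the invariant theory that we need. Section \ref{s3} constructs the diagram of Theorem \ref{C}, and Section \ref{s4} shows that its bottom arrow is surjective. Theorems \ref{B} and \ref{C} are deduced in Section \ref{s5}. In Section \ref{s6} we pass from $K$ to $\tilde K$ and obtain Theorem \ref{A}.

\section{Finite dimensional representations}\label{s2}

\subsection{The open orbit}
The complex pair $(G,H)$ is $(G_{m+1}\times G_m,G_m)$, with $G_m=\GL_m(\C)$ or $\SO_m(\C)$, or is a product of two copies of such a pair. We call $(G_{m+1}\times G_m,G_m)$ a basic pair. Projection to the smaller factor is a $\theta$-equivariant retraction $G\to H$. Hence $C=(H^\theta)^\circ$, and $C$ is a retract of $K$. Let $X$ be the variety of Borel subgroups of $G$. The next two facts, Lemmas \ref{open} and \ref{inv}, are well known, and we include short proofs.

\begin{lem}\label{open}
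The group $H$ has an open orbit $U\subset X$, on which it acts freely.
\end{lem}
\begin{proof}
It suffices to treat a basic pair, and we use induction on $m$. For $m=0$ in the linear case, and for $m=1$ in the orthogonal case, $X$ is a point and $H$ is trivial. Write $\C^{m+1}=\C^m\oplus\C e$.

In the linear case, a generic line and a generic hyperplane containing it have the form $\C(e+v)\subset\ker(e^*-v^*)$, where $v\in\C^m$, $v^*\in(\C^m)^\vee$ and $v^*(v)=1$. The group $G_m$ is transitive on these pairs, with stabilizer $\GL(\ker v^*)$, and the hyperplane modulo the line is $\ker v^*$. In the orthogonal case, a generic isotropic line is $l=\C(e+v)$, where $v\in\C^m$ and $(v,v)=-(e,e)$. The group $G_m$ is transitive on these lines, with stabilizer $\SO(v^\perp)$, and $l^\perp/l\cong v^\perp$. In both cases the fiber of $X$ over such a point is the flag variety of $G_m\times G_{m-1}$, acted on by the stabilizer $G_{m-1}$.
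\end{proof}

\begin{lem}\label{stab}
Let $Q$ be a $\theta$-stable parabolic subgroup with $\h+\fq=\g$, and let $R=Q\cap H$.
\begin{enumerate}
\item[(a)] $Q$ contains a Borel subgroup belonging to $U$, and $R$ is connected.
\item[(b)] $\fc+(\fq\cap\fk)=\fk$, and $R\cap K$ is connected.
\item[(c)] $KQ$ and $H$ meet transversally in $G$, and $KQ\cap H=CR$.
\end{enumerate}
\end{lem}
\begin{proof}
The image of $U$ in $G/Q$ is the open $H$-orbit, which contains the base point. The fiber of $U$ over the base point is a nonempty open subset of an irreducible variety, and $R$ acts simply transitively on it. This proves (a), without any use of $\theta$.

The equality in (b) is obtained by taking $\theta$-fixed parts in $\h+\fq=\g$. In each of our cases, $(K,C)$ is a basic pair, or the product of a basic pair (possibly with trivial groups) and a diagonal pair $(G_q\times G_q,G_q)$. The parabolic subgroup $Q\cap K$ of $K$ decomposes accordingly. Its intersection with $C$ is connected in the basic factor by (a). In the diagonal factor it is an intersection of two parabolic subgroups, and so it is connected too.

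Let $h\in KQ\cap H$. The tangent spaces of $H$ and $KQ$ at $h$ contain the left translates of $\h$ and $\fq$, which gives transversality. The group $hQh^{-1}$ is $K$-conjugate to $Q$, so it is $\theta$-stable, and its Lie algebra together with $\h$ spans $\g$. By (b), the $C$-orbit of $hQ$ is open in the irreducible variety $KQ/Q$. So is the $C$-orbit of the base point. The two orbits therefore coincide, and $h\in CR$.
\end{proof}

\subsection{Invariants in the enveloping algebra}
Let $\h^\perp\subset\g^\vee$ be the annihilator of $\h$, and let $\cZ(\g)$ be the center of $\cU(\g)$. See \cite{Kn} for a noncommutative form of the following lemma.

\begin{lem}\label{inv}
The restriction map $\C[\g^\vee]^G\to\C[\h^\perp]^H$ is surjective.
\end{lem}
\begin{proof}
We may assume that the pair is basic. Then $\h^\perp$ is the Lie algebra of $G_{m+1}$, with elements $x=\left[\begin{smallmatrix}A&u\\ w&a\end{smallmatrix}\right]$. The image of the restriction map is generated by the $G_{m+1}$-invariants of $x$ and the $G_m$-invariants of $A$. By the first fundamental theorem \cite{Pr}, the invariants of $x$ under $\GL_m$, or under $\oO_m$ in the orthogonal case, are generated by $a$, $\operatorname{tr}A^k$ and $wA^ku$ ($k\geq 0$). These lie in the image, as one sees by expanding
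\[
 \det(T-x)/\det(T-A)=T-a-w(T-A)^{-1}u
\]
in powers of $T^{-1}$.

In the orthogonal case we must also consider polynomials $f$ which transform by $\det$ under $\oO_m$. Let $P$ be the Pfaffian of $A$ or of $x$, whichever has even size. At a real zero of $P$, that matrix has a kernel of dimension at least two. So some nonzero vector of $\R^m$ is killed by $A$ and is orthogonal to $u$. The reflection in this vector fixes $x$, whence $f(x)=0$. The polynomial $P$ is irreducible and its real zeros are Zariski dense among its zeros. Thus $f$ is the product of $P$ and an $\oO_m$-invariant.
\end{proof}

\begin{lem}\label{scalar}
Let $E$ be an irreducible algebraic representation of $G$ containing a nonzero $\chi$-eigenvector $s$ of $H$, and let $u\in\cU(\g)^H$. Then $u.s=\gamma s$ for a scalar $\gamma$. If a $(\g,C)$-module $V$ has the infinitesimal character of $E$, then $u$ acts on $\oH^*(\h,C;\chi^{-1}\otimes V)$ by $\gamma$.
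\end{lem}
\begin{proof}
Let $I$ be the left ideal generated by the elements $x-\chi(x)$, $x\in\h$. The graded module associated to $\cU(\g)/I$ is $\C[\h^\perp]$. Since $H$ is reductive, Lemma \ref{inv} shows that $\cZ(\g)$ maps onto $(\cU(\g)/I)^H$. Hence $u=z+u_0$, with $z\in\cZ(\g)$ and $u_0\in I^H$. Then $u.s=\gamma s$, where $\gamma$ is the scalar by which $z$ acts on $E$, and so on $V$.

It remains to see that $u_0$ acts by zero on cohomology. Restriction from $(\g,C)$-modules to $(\h,C)$-modules preserves injectives, because its left adjoint $\cU(\g)\otimes_{\cU(\h)}(\,\cdot\,)$ is exact. So the functors $\oH^i(\h,C;\chi^{-1}\otimes\,\cdot\,)$ form a universal $\delta$-functor on $(\g,C)$-modules. The element $u_0$ defines an endomorphism of this $\delta$-functor. It vanishes in degree zero, since $I$ kills $\chi$-eigenvectors, and therefore it vanishes in all degrees.
\end{proof}

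\subsection{Two sections}\label{sections}
For a weight $\eta$, let $\cL_\eta=G\times_B\C_\eta$ be the corresponding line bundle on $X=G/B$. We take the roots of $B$ to be negative. Then for dominant $\eta$, the space $F_\eta:=\Gamma(X,\cL_\eta)$ is irreducible of highest weight $\eta$. Write $F=F_\lambda$. The functional \eqref{compat} is evaluation at a $\chi$-eigenvector
\[
 s\in F_\lambda,
\]
and $s$ vanishes nowhere on $U$. Let $\omega=2\rho$ be the sum of the positive roots. By Lemma \ref{open}, the action map from $\h\otimes\cO_X$ to the tangent bundle is a map of bundles of equal rank, and it is invertible exactly over $U$. Its determinant is an $H$-invariant section
\[
 t\in F_\omega
\]
whose zero set is $X\setminus U$.

\section{Cohomological representations}\label{s3}

\subsection{Geometric realization}\label{geom}
Let $Q$ be a $\theta$-stable parabolic subgroup. Its $K$-orbit in $G/Q$ is closed. Let $Z\subset X$ be the inverse image of this orbit. It is a smooth closed subvariety of codimension $c=\dim\g/(\fk+\fq)$. The local cohomology sheaf $\cD:=\mathcal H^c_Z(\cO_X)$ is a $K$-equivariant $D$-module. For dominant $\eta$, define the $(\g,K)$-module
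\[
 V_\eta=V_\eta(Q):=\Gamma(X,\cD\otimes\cL_\eta),
\]
and put $V_F(Q):=V_\lambda(Q)$. Note that $V_\eta(G)=F_\eta$.

We use two facts from \cite{BB}. First, for every weight $\eta$, the algebra $\cZ(\g)$ acts on the sheaf $\cD\otimes\cL_\eta$ through the same character as on $\cL_\eta$. In particular, the Casimir element $\Cas$ of the Killing form of $[\g,\g]$ acts by
\[
 e(\eta):=|\eta+\rho|^2-|\rho|^2 .
\]
Second,
\begin{equation}\label{vanish}
 \oH^i(X,\cD\otimes\cL_\eta)=0\qquad\text{for $i>0$ and $\eta$ dominant.}
\end{equation}

\begin{lem}\label{vz}
If $\pi\in\Omega(F)$, then $\pi_K$ is a finite direct sum of modules $V_F(Q)$. If $\pi$ is infinite dimensional, then $Q\neq G$ in every summand.
\end{lem}
\begin{proof}
The module $\pi_K$ is a finite direct sum of irreducible $(\g,K)$-modules which are conjugate under the full maximal compact subgroup. So all of them have nonzero cohomology with coefficients in $F^\vee$, and all are infinite dimensional if $\pi$ is. The center of $\g$ acts on them as it does on $F$. We may treat the two factors of $G_\R$ separately.

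In the essentially unitarizable case, Vogan and Zuckerman \cite[Theorem 5.6]{VZ} show that such a summand is a module $A_\fq(\lambda)$, where $\lambda$ is a character of a Levi factor of the $\theta$-stable parabolic subalgebra $\fq$. By the duality theorem \cite{HMSW,Os}, $A_\fq(\lambda)$ is the local cohomology, along a closed $K$-orbit of $\theta$-stable parabolic subgroups, of the line bundle on the partial flag variety whose space of sections is $F$. Pulling back to $X$ identifies it with a module $V_F(Q)$.

A generic cohomological representation of a general linear group is obtained by the translation functor from a tempered one with trivial coefficients \cite[Section 2.1 and Proposition 1.1]{JLS}. The latter is covered by the previous paragraph, and the translation functor carries $V_0(Q)$ to $V_\lambda(Q)$.
\end{proof}

\subsection{Translations}

\begin{prp}\label{trans}
Let $\lambda$ be any dominant weight such that $F_\lambda$ contains a nonzero $\chi$-eigenvector $s$. Then the map $a:V_\lambda\to V_{\lambda+\omega}$ of multiplication by $t$ induces an isomorphism
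\[
 \oH^*(\h,C;\chi^{-1}\otimes V_\lambda)\cong\oH^*(\h,C;\chi^{-1}\otimes V_{\lambda+\omega}).
\]
\end{prp}
\begin{proof}
Put $E=F_\omega$. For every weight $\eta\neq\omega$ of $E$, we have $|\eta|\leq|\omega|$ and $(\lambda+\rho,\omega-\eta)>0$. Therefore
\[
 e(\lambda+\eta)<e(\lambda+\omega)\qquad\text{and}\qquad e(\lambda+\omega-\eta)>e(\lambda).
\]
Define two elements of $\cZ(\g)$ by
\[
 z:=\prod_{\eta\neq\omega}\frac{\Cas-e(\lambda+\eta)}{e(\lambda+\omega)-e(\lambda+\eta)},\qquad
 z':=\prod_{\eta\neq\omega}\frac{\Cas-e(\lambda+\omega-\eta)}{e(\lambda)-e(\lambda+\omega-\eta)},
\]
where the weights of $E$ are counted with multiplicity.

The bundle $E\otimes\cO_X$ has a $G$-stable filtration with quotients $\cL_\eta$, and the top quotient is the evaluation map onto $\cL_\omega$. Tensor this filtration with $\cD\otimes\cL_\lambda$, and tensor its dual with $\cD\otimes\cL_{\lambda+\omega}$. On the first sheaf, $z$ kills the kernel of the evaluation map and is the identity on the quotient. On the second, $z'$ is a projection onto the subsheaf $\cD\otimes\cL_\lambda$. (This is the splitting argument of \cite{BB}.) On global sections we get factorizations by $(\g,K)$-maps
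\begin{align*}
 z&:\ E\otimes V_\lambda\xrightarrow{\ m\ }V_{\lambda+\omega}\xrightarrow{\ \iota\ }E\otimes V_\lambda,& m\iota&=1,\\
 z'&:\ E^\vee\otimes V_{\lambda+\omega}\xrightarrow{\ \iota'\ }V_\lambda\xrightarrow{\ m'\ }E^\vee\otimes V_{\lambda+\omega},& \iota'm'&=1.
\end{align*}
Here $m$ is multiplication, and $m'(v)=\sum_ke_k^\vee\otimes e_kv$ for dual bases $(e_k)$ and $(e_k^\vee)$. Thus
\[
 a(v)=m(t\otimes v)=(t\otimes1)(m'(v)),
\]
where $t\otimes1$ denotes contraction with $t$.

Choose a compact form of $G$ which meets $H$ in a compact form of $H$. Equip $E$, $F_\lambda$ and $F_{\lambda+\omega}$ with invariant inner products, and $E^\vee$ with the dual one. Then $t^\vee:=\la\,\cdot\,,t\ra\in E^\vee$ is $H$-invariant. Define two $(\h,C)$-maps $V_{\lambda+\omega}\to V_\lambda$ by
\[
 b(v):=(t^\vee\otimes1)(\iota(v)),\qquad b'(v):=\iota'(t^\vee\otimes v).
\]
Then
\[
 ba(v)=(t^\vee\otimes1)\bigl(z.(t\otimes v)\bigr),\qquad ab'(v)=(t\otimes1)\bigl(z'.(t^\vee\otimes v)\bigr).
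\]
The elements $z$ and $z'$ act through $G$-invariant elements of $\operatorname{End}(E)\otimes\cU(\g)$ and $\operatorname{End}(E^\vee)\otimes\cU(\g)$. So $ba$ and $ab'$ are the actions of two elements $u,u'\in\cU(\g)^H$, and these elements do not depend on $Q$.

Take $Q=G$ for a moment. Then $z$ and $z'$ are orthogonal projections, since $\Cas$ is self-adjoint. The product $s':=ts\in F_{\lambda+\omega}$ is a nonzero $\chi$-eigenvector, and
\[
 \la u.s,s\ra=\|z.(t\otimes s)\|^2,\qquad \la u'.s',s'\ra=\|z'.(t^\vee\otimes s')\|^2 .
\]
The first number is nonzero because $m(z.(t\otimes s))=s'$. The second is nonzero because $m'(s)$ lies in the image of $z'$ and $\la m'(s),t^\vee\otimes s'\ra=\|s'\|^2$.

Return to an arbitrary $Q$. By Lemma \ref{scalar}, both $ba$ and $ab'$ act on cohomology by nonzero scalars. Hence $a$ is injective and surjective on cohomology.
\end{proof}

\begin{prp}\label{local}
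The $(\h,C)$-map $\chi^{-1}\otimes V_\lambda\to\Gamma(U,\cD)$ given by $\sigma\mapsto\sigma|_U/s$ induces an isomorphism on $(\h,C)$-cohomology.
\end{prp}
\begin{proof}
Since $U$ is the nonvanishing locus of $t$ and $\cD$ is quasi-coherent, $\Gamma(U,\cD\otimes\cL_\lambda)$ is the direct limit of
\[
 V_\lambda\xrightarrow{\ t\ }V_{\lambda+\omega}\xrightarrow{\ t\ }V_{\lambda+2\omega}\xrightarrow{\ t\ }\cdots.
\]
Proposition \ref{trans} applies to every arrow, with the eigenvectors $t^ks$, and cohomology commutes with direct limits. Finally, $s$ trivializes $\cL_\lambda$ over $U$.
\end{proof}

\subsection{De Rham cohomology}
Assume now that $\h+\fq=\g$. By Lemma \ref{stab}(a), we may take the base point $B$ of $X$ to lie in $U$ and to be contained in $Q$. The projection $G\to X$ then identifies $H$ with $U$, and the inverse image of $Z$ is $KQ$. Put
\[
 N:=\oH^c_{KQ}(G,\cO_G),\qquad N_H:=\oH^c_{CR}(H,\cO_H)=\Gamma(U,\cD),
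\]
where the last equality holds by Lemma \ref{stab}(c). There is a restriction map $N\to N_H$.

Let $K'$ be $K$ or $\tilde K$. Left translation makes $N$ a $(\g,K')$-module, and right translation gives a commuting algebraic action of $B$. The subvarieties
\[
 S_{K'}:=(Q\cap K')\bs Q\subset K'\bs G\qquad\text{and}\qquad Y=(R\cap K)\bs R\subset C\bs H
\]
are smooth and closed of codimension $c$, and the ambient varieties are smooth and affine. The standard complex
\[
 \mathcal A^i:=\Hom_{K'}(\wedge^i(\g/\fk'),N)=\oH^c_{S_{K'}}(K'\bs G,\Omega^i)
\]
is, up to a shift by $c$, the algebraic de Rham complex with supports in $S_{K'}$. The comparison theorem \cite{Ha} and the Thom isomorphism give
\begin{equation}\label{thom}
 \oH^i(\g,K';N)\cong\oH^{i-c}(S_{K'}),\qquad\text{and likewise}\qquad\oH^i(\h,C;N_H)\cong\oH^{i-c}(Y).
\end{equation}
By Lemma \ref{stab}(c), the map $C\bs H\to K'\bs G$ is transversal to $S_{K'}$, with inverse image $Y$. So under \eqref{thom} the map induced by $N\to N_H$ is pullback along $Y\to S_{K'}$.

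View the elements of $V_\lambda$ as elements $\sigma\in N$ with $\sigma(gb)=\lambda(b)^{-1}\sigma(g)$ for $b\in B$. A vector $v\in F$ is likewise the function $g\mapsto\ell(g^{-1}.v)$, where $\ell$ spans $\Hom_B(F,\C_\lambda)$. As $s$ does not vanish at the base point, we may arrange that $\ell(s)=1$. Define a $(\g,K')$-map
\[
 \mu:F^\vee\otimes V_\lambda\to N,\qquad \mu(f\otimes\sigma)(g):=f(g.s)\,\sigma(g).
\]

\begin{lem}\label{mu}
The map $\mu$ induces an isomorphism on $(\g,K')$-cohomology.
\end{lem}
\begin{proof}
Consider the $B$-module $W=\Hom(F,\C_\lambda)$. The associated bundle on $X$ is $F^\vee\otimes\cL_\lambda$. Hence the algebraic group cohomology $\oH^p(B,N\otimes W)$ equals $F^\vee\otimes\oH^p(X,\cD\otimes\cL_\lambda)$. By \eqref{vanish}, $N\otimes W$ is acyclic for $B$, and
\[
 F^\vee\otimes V_\lambda\cong(N\otimes W)^B,\qquad f\otimes\sigma\mapsto\bigl(g\mapsto\sigma(g)f(g\,\cdot\,)\bigr).
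\]
In these terms $\mu$ is the inclusion into $N\otimes W$ followed by evaluation at $s$.

As $K'$ is reductive, the $B$-module $\mathcal A^i$ is a direct summand of a finite sum of copies of $N$. So every $\mathcal A^i\otimes W$ is acyclic, and there is a spectral sequence
\[
 \oH^p(B,\oH^q(\mathcal A)\otimes W)\Longrightarrow\oH^{p+q}((\mathcal A\otimes W)^B)=\oH^{p+q}(\g,K';F^\vee\otimes V_\lambda).
\]
The connected group $B$ acts trivially on the de Rham cohomology $\oH^q(\mathcal A)$. Moreover
\[
 \oH^p(B,W)=\Hom_G(F,\oH^p(X,\cL_\lambda))
\]
is $\C\ell$ for $p=0$, and is zero for $p>0$. Therefore the inclusion $(\mathcal A\otimes W)^B\subset\mathcal A\otimes W$ maps the cohomology of the source isomorphically onto $\oH^*(\mathcal A)\otimes\ell$. The lemma follows since $\ell(s)=1$.
\end{proof}

For $h\in H$ we have $s(h)=\chi(h)^{-1}$ and $f(h.s)=\chi(h)\phi_F(f)$. Thus
\[
 \mu(f\otimes\sigma)|_H=\phi_F(f)\,\sigma|_U/s.
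\]
Combining this with Proposition \ref{local}, Lemma \ref{mu} and \eqref{thom}, we obtain the following.

\begin{prp}\label{square}
For $K'=K$ or $\tilde K$, the restriction map
\[
 \oH^i(\g,K';F^\vee\otimes V_\lambda)\to\oH^i(\h,C;\chi^{-1}\otimes V_\lambda)
\]
is isomorphic to the pullback map $\oH^{i-c}(S_{K'})\to\oH^{i-c}(Y)$.
\end{prp}

\section{Cohomology of homogeneous spaces}\label{s4}

\subsection{Classifying spaces}
Write $\oB M$ for the classifying space of a group $M$.

\begin{lem}\label{class}
Let $G'$ be a connected reductive group, and let $H'$ be a closed subgroup which is a retract of $G'$. Let $P\subset G'$ be a parabolic subgroup such that $H'P$ is open and $P\cap H'$ is connected. Then $\oH^*(\oB P)\to\oH^*(\oB(P\cap H'))$ is surjective.
\end{lem}
\begin{proof}
Let $O=H'/(P\cap H')$ be the open orbit in $G'/P$. The map is the composite of the restrictions in equivariant cohomology
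\[
 \oH^*_{G'}(G'/P)\to\oH^*_{H'}(G'/P)\to\oH^*_{H'}(O).
\]
The first space maps onto $\oH^*(G'/P)$ by \cite{Bo}. By the Leray--Hirsch theorem, its image generates $\oH^*_{H'}(G'/P)$ as a module over $\oH^*(\oB H')$. The retraction shows that $\oH^*(\oB G')\to\oH^*(\oB H')$ is onto. So the first arrow is surjective.

The ring $\oH^*_{H'}(O)=\oH^*(\oB(P\cap H'))$ is generated by Chern classes of representations of $P\cap H'$, that is, of $H'$-equivariant algebraic vector bundles on $O$. It is therefore spanned by classes of equivariant algebraic cycles in the sense of \cite{EG}. Such a cycle extends to $G'/P$ by taking its closure. So the second arrow is surjective.
\end{proof}

\subsection{Symmetric spaces}
We recall a theorem of H.~Cartan (see \cite[Chapter X]{GHV}). Let $M$ be a compact connected Lie group with an involution $\theta$, and let $M_0=(M^\theta)^\circ$. Then the image of $\oH^*(M_0\bs M)\to\oH^*(M)$ is generated by the primitive classes $x$ with $\theta^*x=-x$. Its kernel is the ideal generated by the characteristic classes of positive degree of the principal bundle $M\to M_0\bs M$.

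\begin{lem}\label{sym}
Let $R$ be a connected linear algebraic group with an involution $\theta$ and unipotent radical $R_u$. Put $R_0=(R^\theta)^\circ$ and $Y=R_0\bs R$, and define $\kappa:Y\to R$ by $\kappa(R_0r)=\theta(r)^{-1}r$.
\begin{enumerate}
\item[(a)] $Y$ is homotopy equivalent to a closed connected orientable manifold of real dimension $\dim_\C Y-\dim_\C(R_u/R_u^\theta)$.
\item[(b)] The ring $\oH^*(Y)$ is generated by $\kappa^*\oH^*(R)$ and the characteristic classes of the $R_0$-bundle $R\to Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a $\theta$-stable Levi subgroup $L$ of $R$ (see \cite{Mo}), and a $\theta$-stable compact form $M$ of $L$. Then $R_0=R_u^\theta\rtimes(L^\theta)^\circ$, and $M_0$ is a compact form of $(L^\theta)^\circ$. The inclusions $M\subset R$ and $M_0\subset R_0$ are homotopy equivalences, and hence so is $M_0\bs M\subset Y$. This proves (a), and reduces (b) to $M_0\bs M$.

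If $x\in\oH^*(M)$ is primitive, then $\kappa^*x$ pulls back to $x-\theta^*x$ on $M$. By Cartan's theorem, $\kappa^*\oH^*(M)$ therefore maps onto the quotient of $\oH^*(M_0\bs M)$ by the ideal generated by the characteristic classes of positive degree. Induction on the degree gives (b).
\end{proof}

\begin{prp}\label{onto}
Let $Q$ be $\theta$-stable with $\h+\fq=\g$, and let $S$ and $Y$ be as in Theorem \ref{C}. Then $\oH^*(S)\to\oH^*(Y)$ is surjective.
\end{prp}
\begin{proof}
By Lemma \ref{stab}, $R$ is connected and $R\cap K=(R^\theta)^\circ$. So it suffices to extend the two kinds of generators in Lemma \ref{sym}(b).

Lemma \ref{class} applies to $(K,C,Q\cap K)$ by Lemma \ref{stab}(b). Hence every characteristic class of $R\to Y$ is the restriction of a characteristic class of $Q\to S$.

Lemma \ref{class} also applies to $(G,H,Q)$. The ring $\oH^*(R)$ is generated by the image of the suspension $\oH^j(\oB R)\to\oH^{j-1}(R)$, $j>0$ (see \cite{Bo}), and suspension is natural in the group. Hence $\oH^*(Q)\to\oH^*(R)$ is surjective. The map $\kappa:Y\to R$ is the restriction of the map $S\to Q$ given by the same formula. So the classes in $\kappa^*\oH^*(R)$ extend to $S$ as well.
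\end{proof}

\section{Proofs of Theorems \ref{B} and \ref{C}}\label{s5}

Since $H$ is reductive and $C$ is connected, Poincar\'e duality \cite[Chapter III]{KV} gives a natural isomorphism
\begin{equation}\label{pd}
 \oH^d(\h,C;W)\cong W/\h W
\end{equation}
for every $(\h,C)$-module $W$. It also shows that the product pairing on $\oH^*(\h,C;\C)=\oH^*(C\bs H)$ is perfect.

We first prove Theorem \ref{C}. If no $K$-conjugate of $Q$ satisfies $\h+\fq=\g$, then $Z$ does not meet $U$, and $\Gamma(U,\cD)=0$. The first assertion follows from Proposition \ref{local} and \eqref{pd}. Assume that $\h+\fq=\g$. Part (a) is the combination of Propositions \ref{square} and \ref{onto}.

By (a) and \eqref{pd}, $\Hom_{\h,C}(V,\chi)$ is dual to $\oH^{d-c}(Y)$. We have $d-c=\dim_\C Y$. By Lemma \ref{sym}(a), this cohomology space is one dimensional if $R_u=R_u^\theta$, and is zero otherwise. This proves (b).

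Let $\phi\neq0$. Then $Y$ is homotopy equivalent to a closed oriented manifold $\Sigma$ of dimension $d-c$. By (a), $\phi$ induces maps
\[
 \phi_*:\oH^{i-c}(\Sigma)\to\oH^i(C\bs H).
\]
They are linear over $\oH^*(C\bs H)$, because all the identifications used for the target in Proposition \ref{square} commute with multiplication by invariant forms. In top degree $\phi_*$ is nonzero by \eqref{pd}. So there is a nonzero constant $\gamma$ such that, up to a sign depending on $i$,
\[
 \phi_*(x)\cup y=\gamma\int_\Sigma x\cup y|_\Sigma,\qquad x\in\oH^{i-c}(\Sigma),\quad y\in\oH^{d-i}(C\bs H).
\]
Thus $\phi_*$ is a nonzero multiple of the transpose of $\oH^{d-i}(C\bs H)\to\oH^{d-i}(\Sigma)$, with respect to two perfect pairings, and the two maps have the same rank. The map in (c) is $\phi_*$ preceded by a surjection. Theorem \ref{C} is proved.

The surjectivity in Theorem \ref{B} follows by applying Theorem \ref{C} to each summand in Lemma \ref{vz}. A nonzero period is nonzero on the dense subspace $\pi_K$. By \eqref{pd}, it induces a nonzero map $\oH^d(\h,C;\chi^{-1}\otimes\pi_K)\to\oH^d(\h,C;\C)$. This gives the second assertion of Theorem \ref{B}.

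\section{The case of general linear groups}\label{s6}

\subsection{Two lemmas on the stabilizer}
Let $G_\R=\GL_n(\Bbbk)\times\GL_{n-1}(\Bbbk)$.

\begin{lem}\label{red}
Let $Q$ be $\theta$-stable with $\h+\fq=\g$. If $R_u\subset K$, then $R$ is reductive.
\end{lem}
\begin{proof}
If $\Bbbk=\C$, then $G$, $H$ and $Q$ are products of two factors which $\theta$ interchanges. The same is then true of $R_u$, and $K$ meets each factor trivially. So $R_u$ is trivial.

Let $\Bbbk=\R$. The group $Q$ is the stabilizer of a flag $(E_a)$ in $\C^n$ and a flag $(E'_b)$ in $\C^{n-1}$. Let $\operatorname{pr}:\C^n\to\C^{n-1}$ be the projection. Then $\fr$ consists of the endomorphisms $x$ of $\C^{n-1}$ such that
\[
 x(\operatorname{pr}E_a)\subset E_a\cap\C^{n-1}\quad\text{and}\quad x(E'_b)\subset E'_b\qquad\text{for all }a,b.
\]
This is an associative algebra, possibly without unit, and $R$ is the group of invertible matrices in $1+\fr$. The conditions involve two flags in the source and two flags in the target. Choose one basis adapted to the first two flags, and another adapted to the last two. In these bases the conditions say that certain matrix entries vanish. Hence $\fr$ is spanned by elements of rank one.

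Let $J$ be the largest nilpotent ideal of $\fr$. Then $1+J\subset R_u\subset K$. So $J$ consists of skew-symmetric matrices, and contains no element of rank one. If $y\in\fr$ has rank one, then $yJ$ consists of elements of $J$ of rank at most one, and thus is zero. It follows that $\fr J=0$. Write $\fr=\mathfrak m\oplus J$, where $\mathfrak m$ is a semisimple algebra with unit $\varepsilon$. The map $y\mapsto y-\varepsilon y$ is the projection onto $J$, and it does not increase the rank. It therefore kills all elements of rank one. So $J=0$, and $R$ is a product of general linear groups.
\end{proof}

\begin{lem}\label{char}
Let $(G,H)$ be the basic pair $(\GL_n\times\GL_{n-1},\GL_{n-1})$ over $\C$. Let $Q\neq G$ be a parabolic subgroup such that $\h+\fq=\g$ and $R=Q\cap H$ is reductive. Then $Q$ has a character $\psi$ which is trivial on $Z_G$ and satisfies $\psi|_R={\det}^k$ for some integer $k\neq0$.
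\end{lem}
\begin{proof}
The open orbit $H/R$ is affine, and $G/Q$ is projective of positive dimension. So the complement of the orbit contains an $H$-stable prime divisor. This divisor is the divisor of an $H$-eigensection $\sigma$ of a $G$-equivariant line bundle on $G/Q$. After twisting by a character of $G$, we may assume that $\sigma$ is $H$-invariant.

The space of sections is $F_\alpha\otimes F_\beta^\vee$, where $\alpha\in\mathbb Z^n$ and $\beta\in\mathbb Z^{n-1}$ are dominant. By the classical branching rule, such a representation has an $H$-invariant vector if and only if
\[
 \alpha_1\geq\beta_1\geq\alpha_2\geq\dots\geq\beta_{n-1}\geq\alpha_n,
\]
and the vector is then unique up to a scalar. Such a sequence is a constant sequence plus a sum of nonconstant sequences $(1,\dots,1,0,\dots,0)$. Each of the latter gives an invariant section of a nontrivial line bundle on $X$. By uniqueness, the pullback of $\sigma$ to $X$ is the product of these sections and a nowhere vanishing one. Its divisor is prime, so there is exactly one nonconstant summand.

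Write $|\alpha|$ and $|\beta|$ for the sums of the entries, and put $k:=n|\beta|-(n-1)|\alpha|$. This integer is unchanged by adding a constant sequence. For the nonconstant summand, $|\alpha|=a$ with $1\leq a\leq n-1$, and $|\beta|$ is $a$ or $a-1$. Hence $k$ is $a$ or $a-n$, and is nonzero.

Let $\psi_0$ be the character by which $Q$ acts on the fiber of the line bundle at the base point. It is trivial on $R$, since $\sigma$ is invariant and does not vanish there. On a central element $(x,y)$ its value is $x^{|\alpha|}y^{-|\beta|}$. Then
\[
 \psi(g,g'):=\psi_0(g,g')^{n(n-1)}\,(\det g)^{-(n-1)|\alpha|}\,(\det g')^{n|\beta|}
\]
has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By Lemma \ref{vz}, the period $\phi_\pi$ is nonzero on a summand $V=V_F(Q)$ of $\pi_K$ with $Q\neq G$. By Theorem \ref{C} we may assume that $\h+\fq=\g$, and we have $R_u\subset K$. By Lemma \ref{red}, $R$ is reductive. Put $\tilde S:=S_{\tilde K}$. In view of Proposition \ref{square} and \eqref{pd}, it suffices to show that $\oH^*(\tilde S)\to\oH^*(Y)$ is surjective.

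For a character $\psi$ of $Q$, the quotient $\psi/(\psi\circ\theta)$ is an invertible function on $S$. Let $\delta(\psi)\in\oH^1(S)$ be the class of its logarithmic differential. Define $\delta(\psi)\in\oH^1(Y)$ in the same way for characters of $R$. The map $\delta$ is additive and commutes with restriction, and $\delta(\psi\circ\theta)=-\delta(\psi)$. If $\psi$ is trivial on $Z_G$, then $\delta(\psi)$ comes from $\tilde S$.

The projection $S\to\tilde S$ is a principal bundle under the torus $Z_G/(Z_G\cap K)$. The classes $\delta(\xi)$, for characters $\xi$ of $G$, restrict to generators of the cohomology ring of the fiber. By the Leray--Hirsch theorem, they generate $\oH^*(S)$ as an algebra over $\oH^*(\tilde S)$. By Proposition \ref{onto}, it remains to show that every $\delta(\xi)|_Y$ comes from $\tilde S$.

If $\Bbbk=\R$, then $\xi|_H$ is a power of $\det$, so $\delta(\xi)|_Y$ is a multiple of $\delta(\det)$. With $\psi$ and $k$ as in Lemma \ref{char}, we have $\delta(\det)=k^{-1}\delta(\psi)|_Y$, which comes from $\tilde S$. If $\Bbbk=\C$, the characters of $H$ are generated by the determinants $\det_1$ and $\det_2$ of its two factors, and $\det_1\circ\theta=\det_2^{-1}$. So every $\delta(\xi)|_Y$ is a multiple of $\delta(\det_1)$. Both factors of $Q$ are proper, because $\theta$ interchanges them. Lemma \ref{char}, applied to the first factor, shows that $\delta(\det_1)$ comes from $\tilde S$. The proof of Theorem \ref{A} is complete.

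\begin{thebibliography}{HMSW}

\bibitem[BB]{BB}
A. Beilinson and J. Bernstein, \textit{Localisation de $\g$-modules}, C. R. Acad. Sci. Paris 292 (1981), 15--18.

\bibitem[Bo]{Bo}
A. Borel, \textit{Sur la cohomologie des espaces fibr\'es principaux et des espaces homog\`enes de groupes de Lie compacts}, Ann. of Math. 57 (1953), 115--207.

\bibitem[CC]{CC}
C. Chen and R. Chen, \textit{Non-tempered Gan--Gross--Prasad conjecture for Archimedean general linear groups}, arXiv:2507.04355.

\bibitem[EG]{EG}
D. Edidin and W. Graham, \textit{Equivariant intersection theory}, Invent. Math. 131 (1998), 595--634.

\bibitem[GGP]{GGP}
W. T. Gan, B. Gross and D. Prasad, \textit{Branching laws for classical groups: the non-tempered case}, Compos. Math. 156 (2020), 2298--2367.

\bibitem[GHV]{GHV}
W. Greub, S. Halperin and R. Vanstone, \textit{Connections, curvature, and cohomology, Vol. III}, Academic Press, 1976.

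\bibitem[HMN]{HMN}
T. Hara, T. Miyazaki and K. Namikawa, \textit{Uniform integrality of critical values of the Rankin--Selberg $L$-function for $\GL_n\times\GL_{n-1}$}, 2025.

\bibitem[HKS]{HKS}
M. Harris, T. Kobayashi and B. Speh, \textit{Translation functors, branching problems, and applications to the restriction of coherent cohomology of Shimura varieties}, arXiv:2509.17007.

\bibitem[Ha]{Ha}
R. Hartshorne, \textit{On the De Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 45 (1975), 5--99.

\bibitem[HMSW]{HMSW}
H. Hecht, D. Mili\v ci\'c, W. Schmid and J. Wolf, \textit{Localization and standard modules for real semisimple Lie groups I: The duality theorem}, Invent. Math. 90 (1987), 297--332.

\bibitem[JLS]{JLS}
Y. Jin, D. Liu and B. Sun, \textit{Archimedean period relations for Rankin--Selberg convolutions}, Adv. Math. 478 (2025), 110393.

\bibitem[JT]{JT}
Y. Jin and Z. Tian, \textit{Archimedean modular symbols for Rankin--Selberg convolutions of $\GL_n(\C)\times\GL_n(\C)$ and $\GL_n(\C)\times\GL_{n+1}(\C)$}, arXiv:2607.19133.

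\bibitem[KV]{KV}
A. Knapp and D. Vogan, \textit{Cohomological induction and unitary representations}, Princeton University Press, 1995.

\bibitem[Kn]{Kn}
F. Knop, \textit{Der Zentralisator einer Liealgebra in einer einh\"ullenden Algebra}, J. reine angew. Math. 406 (1990), 5--9.

\bibitem[Ko]{Ko}
T. Kobayashi, \textit{Stability of branching multiplicities for orthogonal Gelfand pairs}, arXiv:2604.22262.

\bibitem[KS1]{KS1}
T. Kobayashi and B. Speh, \textit{Symmetry breaking for representations of rank one orthogonal groups II}, Lecture Notes in Math. 2234, Springer, 2018.

\bibitem[KS2]{KS2}
T. Kobayashi and B. Speh, \textit{How does the restriction of representations change under translations? A story for the general linear groups and the unitary groups}, arXiv:2502.08479.

\bibitem[LLS]{LLS}
J.-S. Li, D. Liu and B. Sun, \textit{Period relations for Rankin--Selberg convolutions for $\GL(n)\times\GL(n-1)$}, Compos. Math. 160 (2024).

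\bibitem[Li]{Li}
W.-W. Li, \textit{Higher localization and higher branching laws}, arXiv:2207.08994.

\bibitem[Mo]{Mo}
G. D. Mostow, \textit{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

\bibitem[Os]{Os}
Y. Oshima, \textit{Localization of cohomological induction}, Publ. Res. Inst. Math. Sci. 49 (2013), 361--391.

\bibitem[Pr]{Pr}
C. Procesi, \textit{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976), 306--381.

\bibitem[Sun1]{Sun1}
B. Sun, \textit{The nonvanishing hypothesis at infinity for Rankin--Selberg convolutions}, J. Amer. Math. Soc. 30 (2017), 1--25.

\bibitem[Sun2]{Sun2}
B. Sun, \textit{Cohomologically induced distinguished representations and cohomological test vectors}, Duke Math. J. 168 (2019), 85--126.

\bibitem[VZ]{VZ}
D. Vogan and G. Zuckerman, \textit{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984), 51--90.

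\end{thebibliography}
\end{document}
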